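**Systèmes dynamiques/Dynamical systems**

Claude

*Autonomous unpublished manuscript*

# Invariant Measures for Kazhdan Groups of Surface Homeomorphisms

**Abstract.** Let a group with Kazhdan's property (T) act on the plane by homeomorphisms and preserve a probability measure with compact support. We prove that a subgroup of finite index fixes the support pointwise. Neither the action nor the measure is assumed to have any regularity, and there is a version for mapping classes. The same conclusion holds for actions isotopic to the identity on compact surfaces other than $S^2$ and $\mathbb{RP}^2$, and on open surfaces with nonabelian fundamental group.

**Mesures invariantes des groupes de Kazhdan d'homéomorphismes de surfaces**

**Résumé.** Si un groupe de Kazhdan agit sur le plan par homéomorphismes en préservant une probabilité à support compact, un sous-groupe d'indice fini fixe ce support point par point. Nous en déduisons un énoncé analogue pour la plupart des surfaces.

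## Version française abrégée

Soit $Z$ un compact du plan, et soit $\mathrm{Mod}(Z)$ le groupe des homéomorphismes à support compact qui préservent $Z$, pris à isotopie près relativement à $Z$.

**Théorème.** *Un sous-groupe de Kazhdan de $\mathrm{Mod}(Z)$ fixe point par point le support de toute probabilité invariante sur $Z$.*

On fait agir le groupe, par la représentation de Burau, sur des échantillons de $N$ points de poids $s/N$. À la limite on obtient des formes hermitiennes invariantes $Q_s$ ayant un nombre fini de carrés négatifs. La propriété (T) entraîne, par continuité en $s$, que le groupe fixe un sous-espace négatif maximal. Pour $s$ grand, aucun disque de mesure positive ne peut alors être disjoint de son image.

## 1. Main results

A homeomorphism of the plane braids any $N$ points sampled from an invariant measure. The braid acts on an eigenspace of the cohomology of a cyclic cover branched at these points, and it preserves a hermitian form. If each point has weight $s/N$, the form has about $s$ negative squares, however large $N$ is. By letting $N$ tend to infinity and then increasing $s$ from zero, we prove:

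**Theorem.** *Let $Z\subset\mathbb R^2$ be compact, let $\Gamma$ be a discrete group with property (T), and let $\Gamma\to\mathrm{Mod}(Z)$ be a homomorphism. Then $\Gamma$ fixes pointwise the support of every $\Gamma$-invariant Borel probability measure on $Z$.*

**Corollaries.** *Let a discrete group $\Gamma$ with property (T) act by homeomorphisms on a connected surface $\Sigma$, preserving a Borel probability measure $\mu$. A subgroup of finite index fixes the support of $\mu$ pointwise in each of the following cases.*

1. *$\Sigma=\mathbb R^2$ and $\mu$ has compact support.*
2. *The homeomorphisms are isotopic to the identity, and $\Sigma$ either is compact and different from $S^2$ and $\mathbb{RP}^2$, or has empty boundary and nonabelian fundamental group.*
3. *$\Sigma$ is closed, orientable and of positive genus, and $\Gamma$ is a lattice in a connected simple Lie group with finite center and real rank at least two.*
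4. *$\Sigma=S^2$ and at least three points have finite orbits.*

*In particular, if $\mu$ has full support, the action factors through a finite group.*

**Remarks.** (1) Zimmer conjectured that smooth area-preserving actions of Kazhdan groups on closed surfaces are finite; see [6]. Polterovich [11] treated non-uniform higher rank lattices in genus at least two. Franks and Handel [8] allowed arbitrary invariant measures, for groups of diffeomorphisms containing a distortion element. The conjecture was recently proved for measure-preserving $C^9$ actions in [14]. These results all need differentiability. Ours apply, for instance, to singular measures on Cantor sets: the action of $SL_3(\mathbb Z)$ on $\mathbb Z_p^3$ does not extend to the plane, however $\mathbb Z_p^3$ is embedded.

(2) We do not settle the general case of $S^2$ and $\mathbb{RP}^2$, nor that of a closed surface on which $\Gamma$ induces infinitely many mapping classes.

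(3) The invariant form for the Burau representation is due to Squier [12]; for its relation to cyclic covers see [3] and [10]. Braids of sampled points and their signatures were introduced into surface dynamics by Gambaudo and Ghys [9]. A related infinite-dimensional hermitian form, in the smooth setting, appears in work of Donaldson [4].

Here $\mathrm{Mod}(Z)$ is the group of compactly supported homeomorphisms of $\mathbb R^2$ preserving $Z$, modulo those joined to the identity by a compactly supported isotopy that fixes $Z$ pointwise.

We use the following facts from [1]. A discrete Kazhdan group is finitely generated and has finite abelianization. Its quotients and subgroups of finite index are Kazhdan. Its cocycles in unitary representations are coboundaries, and its functions conditionally of negative type are bounded. A central extension of it with finite abelianization is Kazhdan (Serre).

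Atoms are easily dealt with. The atoms of a given mass form a finite invariant set, and so give a homomorphism from $\Gamma$ to a braid group. A braid group is torsion-free, and its pure subgroup is an iterated extension of free groups. The homomorphism is therefore trivial, and the atoms are fixed.

In sections 2 to 5 we may thus assume that the invariant measure $\mu$ has no atoms. It then charges at most countably many lines. We choose coordinates in which all horizontal and vertical lines have measure zero.

## 2. Construction of the hermitian forms

Order each $N$-point subset $P$ of the plane lexicographically. The ordered configurations form a convex set, so every path of $N$-point subsets determines an element of the braid group $B_N$. A compactly supported homeomorphism $f$ is isotopic to the identity, uniquely up to homotopy, by Alexander's trick. It therefore defines a braid $\beta(f,P)$, and
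$$\beta(gf,P)=\beta(g,fP)\,\beta(f,P).$$
When $P\subset Z$ and $f$ represents $\gamma\in\Gamma$, the braid depends only on $\gamma$, and we write $\beta(\gamma,P)$.

Fix $M\geq1$ and let $0\le s\le M$. Put $t=e^{2\pi is/N}$ and $\tau=\tan(\pi s/N)$, with $N$ so large that $0\le\tau\le4M/N$. Give $\mathbb C^N$ the norm $\|x\|^2=\frac1N\sum|x_j|^2$. In the Burau representation $B$, the $j$-th generator changes two coordinates:
$$(x_j,x_{j+1})\longmapsto\big((1-t)x_j+tx_{j+1},\;x_j\big).$$
Write $u_j=t^jx_j$ and $v_j=t^jy_j$, and define
$$\ell(x)=\frac1N\sum_j u_j,\qquad Q(x,y)=\frac1N\sum_j u_j\bar v_j-\frac{i\tau}{N}\sum_{j,l}\operatorname{sgn}(l-j)\,u_j\bar v_l .\tag{1}$$
The generator sends $(u_j,u_{j+1})$ to $((1-t)u_j+u_{j+1},\,tu_j)$ and so preserves their sum. Hence $\ell$ is invariant, and the invariance of $Q$ reduces to the case of two variables, where it follows from $t=(1+i\tau)/(1-i\tau)$. Note that $|Q(x,y)|\le(1+4M)\|x\|\|y\|$.

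For $1\le l\le n$ one has
$$\sum_{j=1}^n\operatorname{sgn}(l-j)z^j=\frac{z^l(1+z)-z(1+z^n)}{z-1}.$$
This has three consequences. First, the vectors with $u_j=e^{2\pi imj/N}$, where $m\in\mathbb Z+\frac12$ and $-N/2<m\le N/2$, form an orthonormal basis that diagonalizes $Q$. The eigenvalues are
$$1-\tau\cot(\pi m/N).\tag{2}$$
So the *index* of $Q$, by which we mean its number of negative squares, is
$$k(s)=\#\{m\in\mathbb Z+\tfrac12:\ 0<m<s\}.$$
Second, the constant vector $\mathbf 1$ satisfies
$$Q(\mathbf 1,y)=\frac{t(1+t^N)}{1+t}\,\overline{\ell(y)}.\tag{3}$$
Third, let $2\le n\le N$, and let $y^{(n)}$ be the vector with $u_j=e^{2\pi ij/n}$ for $j\le n$ and $u_j=0$ for $j>n$. Then
$$\ell(y^{(n)})=0,\qquad Q(y^{(n)},y^{(n)})=\frac nN\big(1-\tau\cot(\pi/n)\big).\tag{4}$$

*Local braids.* Let $\eta\le1/(8M)$. Call a braid $L$ *$\eta$-local* if the strands can be divided into consecutive blocks, each of at most $\eta N$ strands, which $L$ braids separately. On vectors supported in one block, (1) gives $\frac12\|x\|^2\le Q(x,x)\le\frac32\|x\|^2$. Moreover $B(L)$ fixes the vectors that are constant on each block. For a Lipschitz function $F$ on $[0,1]$, put $F_N=(F(j/N))_j$. We conclude that, however complicated $L$ may be,
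$$\|B(L)^{\pm1}\|\le2,\qquad \|B(L)^{\pm1}F_N-F_N\|\le3\eta\operatorname{Lip}(F).\tag{5}$$

**Lemma 1.** *Let $g$ be a compactly supported homeomorphism that moves every point by less than $\delta$. If every vertical strip of width $6\delta$ contains at most $\eta N$ points of $P$, then $\beta(g,P)$ is a product of two $\eta$-local braids.*

*Proof.* The image of the line $x=4j\delta$ lies in the strip $|x-4j\delta|<2\delta$. By the Schoenflies theorem there is a homeomorphism $g_1$, compactly supported in the union of these strips, that agrees with $g$ on all these lines. Then $g_1$ fixes the lines $x=(4j+2)\delta$ pointwise, and $g_1^{-1}g$ fixes the lines $x=4j\delta$ pointwise. Alexander's trick in each strip shows that both braids are $\eta$-local. ∎

*Cables.* For $a\in B_r$ and $\mathbf n=(n_1,\dots,n_r)$ with sum $N$, let $a(\mathbf n)$ be obtained by replacing the $i$-th strand by $n_i\ge0$ parallel strands. At a positive crossing of two cables, the values $x_1,\dots,x_n$ on the left cable are carried across unchanged. Each value $y$ on the other cable becomes
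$$t^ny+(1-t)\sum_{j=1}^nt^{j-1}x_j.\tag{6}$$
This operator and its inverse have norm at most $1+2\pi M$. Thus $\|B(a(\mathbf n))\|$ is bounded in terms of $a$ and $M$. If all the $x_j$ equal $x$, then (6) is $t^ny+(1-t^n)x$. So $B(a(\mathbf n))$ takes vectors constant on cables to vectors constant on cables, by a matrix whose entries are fixed polynomials in the $t^{\pm n_i}$.

Cables arise as follows. Suppose that $C=\{c_1,\dots,c_r\}$ and $f(C)$ each have distinct abscissas, and that $P$ consists of $n_i$ points sufficiently near $c_i$ for each $i$. During an isotopy from the identity to $f$, these clusters stay in disjoint small round discs. Hence
$$\beta(f,P)=L\cdot\beta(f,C)(\mathbf n),\tag{7}$$
where $L$ braids each cable separately.

*Discs.* Let $\Delta$ be a closed topological disc whose boundary misses $P$. Choose a compactly supported $g$ such that $g\Delta$ is convex and the vertical strip it spans contains no other points of $gP$. The points of $gP$ in $g\Delta$ then form a block. Set
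$$W(\Delta,P)=B(\beta(g,P))^{-1}\{x:\ x\text{ is supported in this block and }\ell(x)=0\}.$$
This space does not depend on $g$. Indeed, after shrinking the disc, (7) shows that two choices differ by a cable with one thick strand and a braid within that strand. By (6), both preserve the condition on $x$. It follows that
$$B(\beta(f,P))\,W(\Delta,P)=W(f\Delta,fP).\tag{8}$$
One $g$ can serve for two disjoint discs, so (1) gives
$$Q\big(W(\Delta,P),W(\Delta',P)\big)=0\quad\text{if }\Delta\cap\Delta'=\emptyset.\tag{9}$$

## 3. Passage to the limit

Let $Z_0\subset Z$ be the set of points whose $\Gamma$-orbits avoid all rational horizontal and vertical lines. It has full measure. A *sample* is a sequence of finite sets $P\subset Z_0$, with $N=|P|\to\infty$, whose normalized counting measures converge weakly to $\mu$. Samples exist by the law of large numbers, and $\Gamma$ takes samples to samples. For each $\eta>0$ there is a $\delta>0$ such that, along any sample, vertical strips of width $\delta$ eventually contain at most $\eta N$ points.

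We need one more braid. Fix an open square $D$ with rational vertices and sides parallel to the axes. Contract $P\cap D$ vertically toward the top side of $D$, until it lies in a horizontal band containing no other point of $P$. Then translate it to the left of all the other points. Call the resulting braid $\lambda(P)$.

**Proposition.** *Let each of $\alpha,\alpha'$ be either $\lambda$ or $\beta(\gamma,\cdot)$ for some $\gamma\in\Gamma$. Along any sample, the operators $B(\alpha'(P)\alpha(P)^{-1})$ are bounded. For Lipschitz functions $F,G$, the numbers*
$$Q\big(B(\alpha(P))^{-1}F_N,\;B(\alpha'(P))^{-1}G_N\big)\tag{10}$$
*converge to a limit independent of the sample. Both assertions hold uniformly for $0\le s\le M$.*

*Proof.* Fix $\eta\le1/(8M)$. Take a fine rational square grid whose lines contain the sides of $D$, and let $R_1,\dots,R_r$ be its open squares that meet $Z$. Choose points $c_i\in R_i$ with distinct abscissas, and with the same property after applying representatives of the elements $\gamma$ involved. Put $n_i=|P\cap R_i|$. Let $g$ be a homeomorphism, compactly supported in $\bigcup R_i$, that brings each $P\cap R_i$ very near $c_i$. We claim that for large $N$
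$$\alpha(P)=L_1L_2L_3\cdot a(\mathbf n)\cdot\beta(g,P),\tag{11}$$
where the $L_j$ are $\eta$-local and $a\in B_r$ is independent of $P$.

If $\alpha=\beta(f,\cdot)$, then
$$\beta(f,P)=\beta(fgf^{-1},fP)^{-1}\,\beta(f,gP)\,\beta(g,P).$$
The map $fgf^{-1}$ moves points by at most $\max_i\operatorname{diam}f(R_i)$, and the sets $fP$ form a sample. If the grid is fine enough, Lemma 1 applies to the first factor. Formula (7) applies to the second.

If $\alpha=\lambda$, take an isotopy from the identity to $g$ with compact support in $\bigcup R_i$. Apply the motion defining $\lambda$ to the part of this support in $D$, translating by a multiple of the mesh. The transported isotopy preserves the vertical grid lines, so $\lambda(gP)\beta(g,P)\lambda(P)^{-1}$ is $\eta$-local. Also $\lambda(gP)$ is a cable of $\lambda(\{c_i\})$. This proves (11).

Use the same $g$ for $\alpha$ and $\alpha'$. Then
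$$\alpha'(P)\alpha(P)^{-1}=L'\,b(\mathbf n')\,L,$$
where $b\in B_r$ is fixed, $\mathbf n'$ is a fixed rearrangement of $\mathbf n$, and each of $L,L'$ is a product of three $\eta$-local braids. A single choice of $\eta$ now proves boundedness. In turn, (5) shows that $\|B(b(\mathbf n'))\|$ is eventually bounded by a constant independent of $\eta$.

By (5), the number (10) is therefore within $O(\eta)$ of $Q(B(b(\mathbf n'))x,G_N)$. Here $x$ is constant on each cable, where it takes the value of $F$ at the corresponding partial sum of the $n_i'/N$. Since $n_i/N\to\mu(R_i)$, the values of $B(b(\mathbf n'))x$ on the cables converge uniformly in $s$. Formula (1) is then a Riemann sum, and it converges uniformly to a limit independent of the sample. As $\eta$ is arbitrary, the same is true of (10). ∎

Let $V=\mathbb C[\Gamma]\otimes\operatorname{Lip}[0,1]$, with $\Gamma$ acting on the first factor. For $v=\gamma\otimes F$ put
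$$v(P)=B(\beta(\gamma^{-1},P))^{-1}F_N,$$
and extend linearly. Then
$$(\gamma v)(\gamma P)=B(\beta(\gamma,P))\,v(P).\tag{12}$$
By the proposition, we may define
$$Q_s(v,v')=\lim Q(v(P),v'(P))\qquad(s\geq0).$$
Each value is continuous in $s$. Since the limit does not depend on the sample, (12) shows that $Q_s$ is $\Gamma$-invariant.

The index of $Q_s$ is at most $k(s)$, because this holds before passing to the limit. The functions
$$F_m(x)=e^{2\pi i(m-s)x},\qquad m\in\mathbb Z+\tfrac12,\quad 0<m<s,$$
are orthogonal, and $Q_s(F_m,F_m)=1-s/m<0$ by (2). So the index is exactly $k(s)$.

## 4. Properties of the limit forms

Let $V_0\subset V$ be the span of all vectors $\gamma v-v$. We shall prove that $Q_s\geq0$ on $V_0$ for every $s$.

Consider any invariant hermitian form $q$ of finite index $k$. A *frame* is a $k$-tuple $e$ with $q(e_i,e_j)=-\delta_{ij}$. It defines a Hilbert seminorm
$$\|v\|_e^2=q(v,v)+2\sum_i|q(v,e_i)|^2,\tag{13}$$
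which vanishes exactly on the radical and satisfies $|q(v,v')|\le\|v\|_e\|v'\|_e$. All these seminorms are equivalent. If $\|e_i'-e_i\|_e\le\rho\le1$ for all $i$, then $\|v\|_{e'}^2=(1+O_k(\rho))\|v\|_e^2$.

The separated completion $\Pi$ is a Pontryagin space, on which $\Gamma$ acts by bounded operators. We use one standard fact [2, Ch. IX]: if $q\geq0$ on a closed subspace $W$, then $q$ makes $W/(W\cap W^\perp)$ a Hilbert space.

**Lemma 2.** *The form $q$ is nonnegative on $V_0$ if and only if $\Pi$ has a frame of $\Gamma$-fixed vectors.*

*Proof.* Fixed vectors are orthogonal to $V_0$, and $q\geq0$ on the orthogonal complement of a frame. This gives one implication.

Conversely, suppose that $q\geq0$ on the closure $W$ of $V_0$. The space of fixed vectors is $W^\perp$. Put $W_0=W\cap W^\perp$. For $v\in\Pi$, the cocycle $\gamma v-v$ is a coboundary in $W/W_0$, by property (T). So there is a $w\in W$ such that $\gamma(v-w)-(v-w)\in W_0$ for all $\gamma$. Since $\Gamma$ acts trivially on $W_0$, this expression is a homomorphism $\Gamma\to W_0$, and hence is zero. Thus $\Pi=W+W^\perp$. As $q\geq0$ on $W$, the index of $W^\perp$ is $k$. ∎

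Fix a finite symmetric generating set of $\Gamma$. Let $d(e)$ be the maximum of $\|\gamma e_i-e_i\|_e$ over all $i$ and all generators $\gamma$. The next argument follows the method of Fisher and Margulis [7].

**Lemma 3.** *There is an $\varepsilon>0$, depending only on $\Gamma$, its generators and $k$, such that $\Pi$ has a fixed frame whenever it has a frame with $d(e)<\varepsilon$.*

*Proof.* We claim that there are constants $\varepsilon,C$ with the following property: if $d(e)<\varepsilon$, then some frame $e'$ satisfies
$$d(e')\le d(e)/2,\qquad \|e'_i-e_i\|_e\le Cd(e).$$
Iterating this gives the lemma. The successive norms remain uniformly equivalent, and the frames converge to a fixed frame.

If the claim is false, take a counterexample $(\Pi_n,e^n)$ for $\varepsilon=1/n$ and $C=n$, and put $d_n=d(e^n)>0$. Since $\|\gamma v\|_e=\|v\|_{\gamma^{-1}e}$, the norm of each $\gamma$ on $(\Pi_n,\|\cdot\|_{e^n})$ tends to $1$. So $\Gamma$ acts unitarily on a Hilbert ultraproduct of these spaces.

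For each $i$, the sequence $(\gamma e_i^n-e_i^n)/d_n$ defines a cocycle. By property (T) it is the coboundary of a bounded sequence $v_i^n$. Along the ultrafilter, the generators therefore move the vectors $e_i^n-d_nv_i^n$ by $o(d_n)$. The Gram matrix of these vectors is $-I+O(d_n)$. Orthonormalizing them gives a frame at distance $O(d_n)$ from $e^n$ with displacement $o(d_n)$, a contradiction. ∎

Now let $J$ be the set of $s\geq0$ for which $Q_s\geq0$ on $V_0$. It contains $0$, and it is closed by continuity. We show that it is open. Let $s_0\in J$.

Suppose first that $s_0\notin\mathbb Z+\frac12$, so that the index is constant near $s_0$. By Lemma 2 and density, $V$ contains a $Q_{s_0}$-frame with $d(e)<\varepsilon$. For $s$ near $s_0$, orthonormalize this frame with respect to $Q_s$. By (13), its displacement depends continuously on finitely many values of $Q_s$, so it stays below $\varepsilon$. Lemmas 3 and 2 give $s\in J$.

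Suppose next that $s_0=k+\frac12$. Here the index jumps from $k$ to $k+1$, and we correct the form. The functional
$$\ell_s(\gamma\otimes F)=\lim\ell\big((\gamma\otimes F)(P)\big)=\int_0^1e^{2\pi isx}F(x)\,dx$$
is invariant, and so vanishes on $V_0$. Near $s_0$ we have $\ell_s(\mathbf 1)\ne0$. By (3), the decomposition $V=\mathbb C\mathbf 1\oplus\ker\ell_s$ is $Q_s$-orthogonal, and
$$Q_s(\mathbf 1,\mathbf 1)=\frac{\sin2\pi s}{2\pi s}.$$
This number passes from positive to negative at $s_0$, which accounts for the whole jump. Thus $\ker\ell_s$ has index $k$ for all $s$ near $s_0$, and so does the invariant form $Q_s+|\ell_s|^2$ on $V$. This form agrees with $Q_s$ on $V_0$, and the preceding argument applies to it.

Hence $J=[0,\infty)$. By Lemma 2, *the completion $\Pi_s$ of $(V,Q_s)$ has a $\Gamma$-fixed frame for every $s$.*

## 5. Displaced squares

We now prove the theorem. Suppose that some $\gamma$, represented by $f$, moves a point of the support of $\mu$. Choose an open rational square $D$ around this point with $D\cap fD=\emptyset$, and put $a=\mu(D)>0$. Fix $s>1/a$ with $s\notin\mathbb Z+\frac12$, and write $k=k(s)$.

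Along a sample, put $n=|P\cap D|$ and
$$w(P)=B(\lambda(P))^{-1}y^{(n)}.$$
By construction, $w(P)\in W(\Delta,P)$ for a closed square $\Delta\subset D$ containing $P\cap D$ in its interior. By (4),
$$Q(w(P),w(P))\longrightarrow a(1-sa)<0.$$

The proposition shows that $\|w(P)\|$ is bounded. Since $n/N\to a$, the vectors $y^{(n)}$ can be approximated in norm, for large $N$ and as closely as we wish, by vectors $F_N$ with $F$ a fixed Lipschitz function. So the proposition also shows that
$$\varphi(v)=\lim Q(w(P),v(P))$$
exists for every $v\in V$ and is independent of the sample.

The functional $\varphi$ extends continuously to $\Pi_s$. Indeed, the eigenvalues (2) are bounded away from zero, and the negative ones belong to the vectors $(F_m)_N$. Hence $\limsup\|v(P)\|\le C\|v\|_{e^0}$, where $e^0$ is the frame obtained by normalizing the $F_m$.

Consider
$$\xi(P)=w(P)-B(\beta(\gamma,\gamma^{-1}P))\,w(\gamma^{-1}P).$$
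The first term belongs to a disc in $D$, and by (8) the second belongs to a disc in $fD$. They are orthogonal by (9), so
$$Q(\xi(P),\xi(P))\longrightarrow2a(1-sa)<0.$$
On the other hand, (12) gives
$$Q(\xi(P),v(P))\longrightarrow\varphi(v-\gamma^{-1}v)\qquad(v\in V).$$

Choose $v_1,\dots,v_k\in V$ close to a fixed frame of $\Pi_s$. The numbers $\varphi(v_i-\gamma^{-1}v_i)$ are then as small as we please. So for large $N$, the Gram matrix of the $k+1$ vectors
$$\xi(P),\ v_1(P),\ \dots,\ v_k(P)$$
is negative definite. But $Q$ has index $k$ on $\mathbb C^N$. This contradiction proves the theorem.

## 6. The corollaries

For (1), let $Z$ be the support of $\mu$. We may assume that $\Gamma$ preserves orientation. Let $T\in\mathrm{Mod}(Z)$ be the Dehn twist about a large circle, which is central. On a round disc containing $Z$, each element of $\Gamma$ agrees with a compactly supported homeomorphism, whose class is unique up to a power of $T$. This gives a homomorphism $\Gamma\to\mathrm{Mod}(Z)/\langle T\rangle$, and by pullback a central extension $\widetilde\Gamma\to\mathrm{Mod}(Z)$ of $\Gamma$.

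If $\widetilde\Gamma$ has finite abelianization, it is Kazhdan and the theorem applies. Otherwise there is a nonzero homomorphism $\widetilde\Gamma\to\mathbb Z$, which must be nonzero on $T$. Its kernel maps isomorphically onto a subgroup of finite index in $\Gamma$, and we apply the theorem to this kernel.

For (2), the closed disc reduces to (1) by radial extension. In the other cases we double along the boundary and pass to the orientation cover. Thus $\Sigma$ is the torus, or it is orientable and without boundary, with nonabelian fundamental group $\pi$. We first lift the action to the universal cover and extend it to a closed disc.

On the torus, the mean translation $\int(\tilde\gamma x-x)\,d\mu$ is a homomorphism on the group of lifts. It induces a homomorphism $\Gamma\to\mathbb R^2/\mathbb Z^2$, which has finite image. Replace $\Gamma$ by the kernel and take the lifts with mean translation zero. They move points a bounded distance, so they extend by the identity to the circle at infinity.

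In the nonabelian case, choose a complete hyperbolic metric for which the limit set of $\pi$ is the whole circle. One obtains such a metric by gluing pairs of pants with cusps or with cuffs of length one. Each $\gamma$ has a unique lift commuting with $\pi$, and these lifts form an action. A lift carries the axis of any hyperbolic element of $\pi$ to an arc at bounded distance from it, respecting direction and sides. Such axes cut off arbitrarily small neighborhoods of every boundary point. So again the lifts extend by the identity to the circle.

In both cases $\Gamma$ now acts on the plane by homeomorphisms supported in a closed disc. It remains to find an invariant probability measure lying over $\mu$. This is an instance of the cocycle argument of Zimmer [13].

Let $\tilde\mu$ be the periodic lift of $\mu$, and let $A$ be a Borel fundamental domain. The Euclidean and hyperbolic distances are conditionally of negative type [1]. By Schoenberg's theorem, so is $b\circ\operatorname{dist}$, where
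$$b(r)=\sum_n(1-e^{-\varepsilon_nr}).$$
The function $b$ is increasing, subadditive and unbounded. If $\varepsilon_n>0$ tends to zero fast enough, then
$$\psi(\gamma)=\int_Ab\big(\operatorname{dist}(x,\gamma x)\big)\,d\tilde\mu$$
is finite on the generators, and hence on $\Gamma$. Since $\psi(\gamma'\gamma^{-1})=\int_Ab(\operatorname{dist}(\gamma x,\gamma'x))\,d\tilde\mu$, the function $\psi$ is conditionally of negative type, and so it is bounded.

Consequently, for each $\varepsilon>0$ one ball contains all but $\varepsilon$ of the mass of every set $\gamma A$. Let $\rho$ be the element of least norm in the closed convex hull of the functions $1_{\gamma A}$ in $L^2(\tilde\mu)$. It is invariant and nonnegative, and $\int\rho\,d\tilde\mu\geq1$. By Fatou's lemma, the sum of its deck translates is at most $1$. Hence $\rho\tilde\mu$ is an invariant probability measure that projects to $\mu$. The theorem shows that its support is fixed, and (2) follows.

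For (3), the image of $\Gamma$ in the mapping class group is finite. In genus at least two this is the theorem of Farb and Masur [5], and in genus one it holds because $GL_2(\mathbb Z)$ is virtually free. So (2) applies to a subgroup of finite index.

For (4), a subgroup of finite index preserves orientation and fixes three points. Its elements are isotopic to the identity on the complement of these points, and we apply (2) to the restriction of $\mu$ there, if it is nonzero.
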